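\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[UKenglish]{babel}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern,microtype}
\usepackage{amssymb,mathtools,amsthm}
\usepackage{tikz-cd}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.3em}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\fr}{\mathrm{fr}}
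\newcommand{\pf}{\mathrm{pf}}
\newcommand{\DA}{\mathrm{DA}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\DAe}{\DA^{\eff}_{\et}}
\newcommand{\DMe}{\DM^{\eff}_{\et}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\bn}{\mathbf n}
\newcommand{\hM}{\widehat M}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title[Effective \'etale motives and transfers]{Effective \'etale motives with and without transfers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that \'etale motives acquire their transfers before the Tate object is inverted. If $S$ is any quasi-compact quasi-separated scheme and $R$ is any commutative ring, then adding transfers gives an equivalence $\DAe(S,R)\simeq\DMe(S,R)$. Stabilization recovers Zhang's comparison theorem and removes its noetherian and dimension hypotheses. The proof has two geometric parts. First, a degeneration of Artin--Schreier covers shows that relative Frobenius morphisms are invertible on effective \'etale motives without transfers. Second, over a local base, we split effective cycles up to homotopy into multivalued points that are single-valued on the closed fibre. Rigidity takes care of torsion coefficients. We deduce the localization property for effective \'etale motives with transfers, and a comparison over the sphere spectrum in which framed correspondences replace finite ones.
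\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
A presheaf with transfers is functorial for finite multivalued maps between smooth schemes. In the \'etale topology this structure becomes redundant once the Tate object has been inverted: Zhang \cite[Theorem~1.1]{Zhang} proved this over all noetherian bases of finite dimension. We prove that the inversion is unnecessary. Homotopy invariance and \'etale hyperdescent already force transfers to exist and to be unique.

Let $S$ be a quasi-compact quasi-separated scheme and $R$ a commutative ring. Denote by $\DAe(S,R)$ the $\infty$-category of $\A^1$-invariant \'etale hypersheaves of complexes of $R$-modules on smooth $S$-schemes, and by $\DMe(S,R)$ the corresponding category with finite transfers. Over a noetherian base, transfers are defined by the relative cycles of Suslin and Voevodsky, as in \cite{CDEt,Zhang}. In general we use the extension of these cycles that commutes with limits of affine schemes; see Section~\ref{sec:cycles-def}. Graphs of morphisms define a functor
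\[
 F^{\eff}_{S,R}:\DAe(S,R)\longrightarrow\DMe(S,R).
\]

\begin{theorem}[Effective comparison]\label{thm:main}
Let $S$ be any quasi-compact quasi-separated scheme and $R$ any commutative ring. Then $F^{\eff}_{S,R}$ is a symmetric monoidal equivalence, natural in $S$ and in $R$. So is its Tate stabilization $\DA_{\et}(S,R)\to\DM_{\et}(S,R)$.
\end{theorem}

The last assertion, restricted to noetherian $S$ of finite dimension, is Zhang's theorem. The effective assertion does not follow formally from the stable one, which gives no information about objects killed by a Tate twist. We derive Theorem~\ref{thm:main} from the following statement about presheaves.

\begin{theorem}[Graph comparison]\label{thm:graph}
Let $X$ be smooth, separated and finitely presented over a quasi-compact quasi-separated scheme $S$. The graph map $\Z[X]\to\Z_{\tr}(X)$ becomes an equivalence in $\DAe(S,\Z)$.
\end{theorem}

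\subsection*{Earlier comparisons}
The stable rational comparison is due to Morel over perfect fields, and to Cisinski and D\'eglise over excellent geometrically unibranch bases \cite[Theorems~16.1.4 and~16.2.18]{CD}. Zhang removed these conditions and allowed all coefficient rings \cite{Zhang}. In \cite{ZhangSlice} he treats stable Nisnevich motives, again over noetherian bases of finite dimension, after inverting the residue characteristics. Both papers use stability to reduce to cycles on split tori.

Less is known for effective motives. With coefficients in a $\Q$-algebra, Ayoub proved the comparison over normal bases of characteristic zero \cite[Th\'eor\`eme~B.1]{Ayoub}. Vezzani treated normal varieties over a perfect field of characteristic $p$, but only after perfecting the base and formally inverting relative Frobenius morphisms \cite{Vezzani}. As far as we know, Theorem~\ref{thm:main} is new even for $S=\Spec\F_p$ and $R=\Q$. With torsion coefficients, the comparison follows from the effective rigidity theorems of Bachmann \cite{Bachmann} and of Cisinski and D\'eglise \cite{CDEt}, which we use.

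\subsection*{Frobenius, localization, and framed transfers}
The first step shows that the Frobenius localization in Vezzani's theorem changes nothing for schemes.

\begin{theorem}[Frobenius invariance]\label{thm:frob}
Let $B$ be a quasi-compact quasi-separated $\F_p$-scheme, and let $X$ be smooth, separated and finitely presented over $B$. For every $R$, the relative Frobenius $X\to X^{(p)}$ induces an equivalence in $\DAe(B,R)$.
\end{theorem}

After inverting $p$, invariance under perfection was proved by Elmanto and Khan for $\PP^1$-spectra \cite{EK}, and by Garkusha for framed motives over a field \cite{Garkusha}. In both settings one has transfers along inseparable extensions from the start. Here they must be constructed.

\begin{corollary}[Localization]\label{cor:loc}
Let $S$ and $R$ be as in Theorem~\ref{thm:main}, and let $i:Z\to S$ be a closed immersion with quasi-compact open complement $j$. On $\DMe(-,R)$, the functor $i_*$ is fully faithful and
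\[
 j_\sharp j^*\longrightarrow\id\longrightarrow i_*i^*
\]
is a cofibre sequence. If $S$ is noetherian of finite dimension, the same holds for the Nisnevich categories $\DM^{\eff}(-,\Q)$.
\end{corollary}

There is also a version over the sphere spectrum. Let $\SH^{S^1}_{\et}(S)$ be the category of $\A^1$-invariant \'etale hypersheaves of spectra, and let $\SH^{S^1,\fr}_{\et}(S)$ be its analogue with the framed transfers of \cite{EHKSY}. \'Etale framed motives over a field are studied in \cite{DS}.

\begin{theorem}[Framed comparison]\label{thm:framed}
For every quasi-compact quasi-separated scheme $S$, the functor $\SH^{S^1}_{\et}(S)\to\SH^{S^1,\fr}_{\et}(S)$ is an equivalence.
\end{theorem}

\subsection*{The geometric argument}
The Frobenius of a curve is the fibre at $s=0$ of the family $x^p-s^{p-1}x=t$. The group $\Z/p$ acts on this family, freely where $s\ne0$ and trivially where $s=0$. \'Etale descent controls the first locus. By purity, the second contributes only a Tate twist of the Frobenius, and a collapse map inverts that twist. Averaging over $\Z/p$ then inverts the Frobenius itself.

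For the rational graph comparison we induct on the dimension and work along the closed fibre of a local base. We consider effective rational cycles whose multiplicities are required to be integers only on that fibre. Such a cycle has a reduction, which is a point of a perfected symmetric power over the residue field. The diagonals of this symmetric power admit retractions. In mixed characteristic a point produced by such a retraction need not lift to a section, but it lifts to a cycle of degree one, and the space of lifts is contractible. This allows us to contract onto the diagonals, for every smooth $X$ with \'etale coordinates and in every characteristic.

We do not use Zhang's theorem, but we borrow several ideas from its proof. These are the passage through monoids of effective cycles, which goes back to \cite{VoevEM}; the induction by a linear homotopy defined near a diagonal; the use of an elementary symmetric function as a substitute for the mean; and the assembly of the rational and torsion cases. Contracting spaces of lifts is the method of the gluing theorem of Morel and Voevodsky \cite{MV}. The cycles of degree one replace the power maps, telescopes and seminormalization of \cite{Zhang}, and free the argument from tori.

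\subsection*{Organization and conventions}
Section~\ref{sec:formal} reduces Theorems~\ref{thm:main} and~\ref{thm:graph} to rational coefficients over bases of finite type over $\Z$. Section~\ref{sec:frob} proves Theorem~\ref{thm:frob}. Section~\ref{sec:local} studies cycles along a closed fibre, and Section~\ref{sec:error} splits them into cycles of degree one. Section~\ref{sec:conclusion} proves the main theorem, and Section~\ref{sec:framed} treats framed transfers.

Base schemes are quasi-compact and quasi-separated. The objects of $\Sm_S$ are the smooth separated $S$-schemes of finite presentation, and $h_X$ is the presheaf represented by $X$. Stalks are \'etale stalks. Tensor products and colimits of complexes are derived.

\section{Relative cycles and reduction to rational coefficients}\label{sec:formal}

\subsection{Effective motives and closed fibres}
Let $P(S,R)$ be the derived $\infty$-category of presheaves of $R$-modules on $\Sm_S$. An object is \emph{local} if it is an $\A^1$-invariant \'etale hypersheaf. Write $L:P(S,R)\to\DAe(S,R)$ for the localization, $R[X]=R[h_X]$, and $M(X)=LR[X]$. A map inverted by $L$ is a \emph{motivic equivalence}, and an object killed by $L$ is \emph{motivically trivial}.

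Motivic equivalences are generated by the stalkwise quasi-isomorphisms and the shifts of the projections $R[X\times\A^1]\to R[X]$. They are preserved by tensor products, by pullback of presheaves, by $f_\sharp$ for smooth $f$, and by extension and restriction of coefficients. They can be detected Zariski locally on $S$. If $S$ is affine, we may restrict presheaves to the affine objects of $\Sm_S$.

Over an $\F_p$-scheme the constant presheaf $\F_p$ is motivically trivial. Indeed, it is \'etale locally the fibre of the Artin--Schreier endomorphism of $\mathbb G_a$, and $\mathbb G_a$ is $\A^1$-contractible.

\begin{lemma}\label{lem:fibres}
Let $S$ be affine and let $\pi:G\to G'$ be a map of presheaves of sets. Suppose that $G\times_{G'}h_U\to h_U$ is an $\A^1$-homotopy equivalence for every affine $U$ and every map $h_U\to G'$. Then $R[-]$ sends every base change of $\pi$ to a motivic equivalence.
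\end{lemma}
\begin{proof}
On the affine site, a presheaf over $G'$ is a homotopy colimit of representables over $G'$. Base change along $\pi$ and linearization both preserve homotopy colimits.
\end{proof}

Let $i:Z\to S$ be a closed immersion with quasi-compact complement $j$. Put
\[
 \mathbf1_Z=\cofib\bigl(R[S\setminus Z]\to R[S]\bigr),\qquad (i_*F)(U)=F(U_Z).
\]
Tensoring with $\mathbf1_Z$ preserves the stalks at points over $Z$ and kills the others.

\begin{lemma}\label{lem:closed}
\begin{enumerate}
\item The functor $F\mapsto\mathbf1_Z\otimes i_*F$ from $P(Z,R)$ to $P(S,R)$ preserves colimits and motivic equivalences.
\item For $X\in\Sm_S$, the map $\mathbf1_Z\otimes R[h_X]\to\mathbf1_Z\otimes R[i_*h_{X_Z}]$ is a motivic equivalence.
\item If $j^*F$ is motivically trivial, then $F\to\mathbf1_Z\otimes F$ is a motivic equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Colimits are computed sectionwise. The stalk of $i_*F$ at a point of $U$ over $Z$ is the stalk of $F$ at the same point of $U_Z$, so stalkwise equivalences are preserved. Finally, scalar multiplication contracts $i_*h_{\A^1}$.

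(ii) On stalks both sides satisfy Mayer--Vietoris in $X$. We may therefore assume that $S$ is affine and that $X$ is affine and \'etale over $\A^d$. By Hensel's lemma, on stalks over $Z$ the map $h_X\to i_*h_{X_Z}$ is a base change of $h_{\A^d}\to i_*h_{\A^d_Z}$. A section of the last presheaf over an affine $U$ lifts to some $c\in\mathcal O(U)^d$, and $(x,\lambda)\mapsto(1-\lambda)x+\lambda c$ contracts the presheaf of all lifts. Apply Lemma~\ref{lem:fibres}.

(iii) The fibre of the map is $j_\sharp j^*F$.
\end{proof}

\begin{lemma}[Continuity]\label{lem:continuity}
Let $S=\lim S_a$ be a directed limit of affine schemes, with projections $f_a$ and transition maps $f_{ba}$. Let $F_a\in P(S_a,R)$ be a system with compatible maps $f_{ba}^*F_a\to F_b$, and put $F=\colim f_a^*F_a$. For $U\in\Sm_{S_a}$,
\[
 F(U\times_{S_a}S)\simeq\colim_{b\ge a}F_b(U\times_{S_a}S_b).
\]
If $R=\Q$, all the schemes are noetherian of finite dimension, and every $F_a$ is local, then $F$ is local.
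\end{lemma}
\begin{proof}
Since $\Sm_S=\colim\Sm_{S_a}$, the formula holds for the system generated by one representable at one stage. These systems generate all systems under shifts and colimits.

In the second situation, locality is equivalent to $\A^1$-invariance, Nisnevich excision, and the conditions $F(U)\simeq F(U')^{hG}$ for finite Galois covers $U'\to U$ with group $G$; see \cite[\S3.3]{CD}. The diagrams involved descend to a finite stage. With rational coefficients, each condition is preserved by filtered colimits.
\end{proof}

\subsection{Finite correspondences over a general base}\label{sec:cycles-def}
Let $X\in\Sm_S$ and let $T$ be any $S$-scheme. For a geometric point $t:\Spec\Omega\to T$, with $\Omega$ algebraically closed, let $X(t)$ be the set of $S$-morphisms $\Spec\Omega\to X$. Consider families $\alpha=(\alpha_t)$ with $\alpha_t\in\Q[X(t)]$. Such a family \emph{splits} over $T'\to T$ if there are finitely many $a_l\in\Q$ and $x_l\in X(T')$ with
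\begin{equation}\label{eq:split}
 \alpha_t=\sum_l a_l[x_l(t)]\qquad\text{for all geometric points $t$ of $T'$.}
\end{equation}
It is a \emph{cycle} if every affine scheme $T_0$ over $T$ admits finitely many finite, finitely presented, jointly surjective morphisms $T'\to T_0$ over which it splits. Let $\Q_{\tr}(X)(T)$ be the group of cycles.

The coefficients of $\alpha_t$ are the \emph{multiplicities} at $t$, and their sum is the \emph{degree}. The cycle is \emph{effective} if all multiplicities are nonnegative. It is \emph{integral} if each $\alpha_t$ is the base change of a zero-cycle with integer coefficients over the residue field of $T$ at the image of $t$. Integral cycles form a subgroup $\Z_{\tr}(X)(T)$. In \eqref{eq:split} the points $x_l(t)$ have bounded degree over the residue fields of $T_0$. Hence $\Z_{\tr}(X)(T)\otimes\Q=\Q_{\tr}(X)(T)$ when $T$ is quasi-compact.

For noetherian $T$ these are the groups of rational, respectively universally integral, finite relative cycles of Suslin and Voevodsky \cite{SV,CD}, with $\alpha_t$ the pullback to $t$. Indeed, the support of a finite relative cycle is finite over $T$. There is thus a finite cover of $T$ by integral schemes over which the dominant components of the support are graphs, and the cycle splits there. Conversely, rational relative cycles are determined by their geometric fibres and form a qfh sheaf \cite[Theorem~10.5.6]{CD}, so the expressions \eqref{eq:split} descend. In particular, a closed subscheme $W\subset X_T$ that is finite locally free over $T$ defines an integral cycle $[W]$, whose multiplicities are the lengths of the local rings of the geometric fibres. By noetherian approximation this remains true for any $T$.

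Pushforward in $X$ and external product are defined at each geometric point. Composition is defined by $(\beta\circ\alpha)_t=\sum_y\alpha_t(y)\beta_y$, where $\alpha_t(y)$ is the multiplicity of $y$. Splitting the cycles involved one after the other shows that these operations produce cycles. They preserve integrality, since zero-cycles with integer coefficients can be pushed forward along finite field extensions. We obtain an additive symmetric monoidal category of finite correspondences, with morphism groups $\Z_{\tr}(X)(U)$. It is the usual one if $S$ is noetherian.

\begin{lemma}\label{lem:finitary}
The functors $\Q_{\tr}(X)$ and $\Z_{\tr}(X)$ send directed limits of affine $S$-schemes to colimits.
\end{lemma}
\begin{proof}
By \eqref{eq:split} and Chevalley's theorem, the locus where a cycle vanishes is constructible. For later use, note that so are the loci where it is effective, has a given degree, or has integer multiplicities.

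Let $T=\lim T_a$. A constructible subset of $T_a$ with empty inverse image in $T$ has empty inverse image at a finite stage. This gives injectivity for $\Q_{\tr}(X)$. For surjectivity, descend the splitting data of a cycle to some $T_a$. The locus in each product $T'\times_{T_a}T''$ where the two expressions differ is constructible, so it becomes empty at a finite stage. The expressions then define a cycle.

It remains to show that a cycle $\alpha$ over $T_a$ which is integral over $T$ is integral at a finite stage. Suppose $\alpha$ is integral at a point $t\in T_b$. The field $\kappa(t)$ is the filtered colimit of the coordinate rings of the finitely presented affine subschemes of $T_b$ containing $t$. Over one of these, $\alpha$ is an integer combination of finite locally free subschemes, by the injectivity just proved. So the set $N_b\subset T_b$ where $\alpha$ is not integral is closed, hence compact, in the constructible topology. If no $N_b$ were empty, there would be a point $t\in T$ with image $t_b\in N_b$ for all $b$. But an integral expression for $\alpha$ over $\kappa(t)=\colim\kappa(t_b)$ descends to some $\kappa(t_b)$, a contradiction.
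\end{proof}

\subsection{The graph criterion}
Let $P^{\tr}(S,R)$ be the derived category of additive presheaves of $R$-modules on finite correspondences. The graph functor gives an adjunction
\[
 \gamma^*:P(S,R)\rightleftarrows P^{\tr}(S,R):\gamma_*,
 \qquad \gamma_*\gamma^*R[X]=\Z_{\tr}(X)\otimes R.
\]
The functor $\gamma_*$ is conservative and preserves colimits. The category $\DMe(S,R)$ is the localization of $P^{\tr}(S,R)$ at the images of the motivic equivalences. Its objects are those $F$ for which $\gamma_*F$ is local. For noetherian $S$ this is the category of \cite{CDEt}, because \'etale hypercohomology can be computed after forgetting transfers \cite[Proposition~2.2.3]{CDEt}. Put
\[
 K_S(X)=\cofib\bigl(\Z[X]\to\Z_{\tr}(X)\bigr)\in P(S,\Z).
\]

\begin{proposition}[Graph criterion]\label{prop:criterion}
If $K_S(X)$ is motivically trivial for all $X\in\Sm_S$, then $F^{\eff}_{S,R}$ is an equivalence for all $R$.
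\end{proposition}
\begin{proof}
The unit $F\to\gamma_*\gamma^*F$ is a motivic equivalence for $F=R[X]$. It is therefore one for every $F$, as both sides preserve colimits. Hence $\gamma_*\gamma^*$ preserves motivic equivalences. The maps of $P^{\tr}(S,R)$ inverted by $L\gamma_*$ form a strongly saturated class, which we have just seen to contain the generators of the localization. So $\gamma_*$ commutes with localization, and the unit of the localized adjunction is invertible. Its right adjoint is conservative, so it is an equivalence.
\end{proof}

\subsection{Torsion coefficients and passage to the limit}
The next argument is the effective form of \cite[\S2.4]{Zhang}.

\begin{proposition}\label{prop:torsion}
Let $S$ be of finite type over $\Z$. Then $K_S(X)\otimes\F_\ell$ is motivically trivial for every $X\in\Sm_S$ and every prime $\ell$.
\end{proposition}
\begin{proof}
Suppose first that $\ell$ is invertible on $S$. Restriction to the small \'etale site defines equivalences
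\[
 \DAe(S,\F_\ell)\simeq D(S_{\et},\F_\ell),\qquad
 \DMe(S,\F_\ell)\simeq D(S_{\et},\F_\ell),
\]
by \cite[Corollary~3.2]{Bachmann} and \cite[Theorem~4.5.2]{CDEt} respectively. Thus forgetting transfers is an equivalence. It also preserves motivic equivalences \cite[Proposition~2.2.8]{CDEt}, so the unit at $M(X)$ is the localized graph map. This map is therefore invertible.

In general, let $Z\subset S$ be defined by $\ell$. The constant presheaf $\F_\ell$ is motivically trivial over $Z$. By Lemma~\ref{lem:closed}(i), so is $\mathbf1_Z\in P(S,\F_\ell)$. Now apply Lemma~\ref{lem:closed}(iii) and the first case.
\end{proof}

\begin{proposition}\label{prop:reduction}
Suppose that $K_S(X)\otimes\Q$ is motivically trivial whenever $S$ is of finite type over $\Z$ and $X\in\Sm_S$. Then Theorem~\ref{thm:graph} holds.
\end{proposition}
\begin{proof}
Let $S$ be of finite type over $\Z$. By Proposition~\ref{prop:torsion}, every prime acts invertibly on $LK_S(X)$. This object therefore equals its rationalization, which is zero.

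For general $S$ the question is local, so assume $S$ affine. Write $S=\lim S_a$ with $S_a$ affine of finite type over $\Z$, and descend $X$ to $X_a\in\Sm_{S_a}$. By Lemmas~\ref{lem:continuity} and~\ref{lem:finitary}, the map $\colim f_a^*K_{S_a}(X_a)\to K_S(X)$ is an equivalence on affine schemes. Its source is motivically trivial.
\end{proof}

\section{Frobenius and Artin--Schreier degeneration}\label{sec:frob}
Let $B$ be an affine scheme of finite type over $\F_p$. We work in $\DAe(B,R)$, where $p$ acts invertibly. For a closed subset $Z\subset Y$, put $M_Z(Y)=\cofib(M(Y\setminus Z)\to M(Y))$. By excision, this object does not change when $Y$ is replaced by an \'etale $Y$-scheme that is isomorphic to $Y$ over $Z$. Let
\[
 \TT=\cofib\bigl(M(\infty)\to M(\PP^1)\bigr)\simeq M_0(\PP^1)\simeq M_0(\A^1).
\]

\subsection{Frobenius after one twist}
Let $\varphi$ be the absolute Frobenius of $B$, so that $\varphi^*M(X)=M(X^{(p)})$. The relative Frobenius morphisms $F_X:X\to X^{(p)}$ are natural in $X$ and satisfy $F_{X^{(p)}}=(F_X)^{(p)}$. By the universal property of $\DAe(B,R)$, they extend to a natural transformation $\Phi:\id\to\varphi^*$ with $\Phi_{\varphi^*E}\simeq\varphi^*\Phi_E$.

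\begin{lemma}\label{lem:left}
If $\Phi_E$ has a left inverse, then it is an equivalence.
\end{lemma}
\begin{proof}
If $\tau\Phi_E\simeq\id$, then naturality gives $\Phi_E\tau\simeq\varphi^*(\tau)\Phi_{\varphi^*E}\simeq\varphi^*(\tau\Phi_E)\simeq\id$.
\end{proof}

\begin{lemma}\label{lem:tate}
The map $x\mapsto x^p$ induces an automorphism of $\TT$.
\end{lemma}
\begin{proof}
The polynomials $x^p-\lambda x$ give a homotopy, fixing $\infty$, to $\wp(x)=x^p-x$. The map induced by $\wp$ factors as
\[
 \TT\longrightarrow\bigoplus_{a\in\F_p}M_a(\PP^1)\longrightarrow M_0(\PP^1).
\]
It is thus a sum of $p$ maps, each of which is an equivalence by excision. These maps agree, because $\wp$ is invariant under translation by $\F_p$, and translations act on $\TT$ by maps homotopic to the identity. So $\wp$ induces $p$ times an equivalence.
\end{proof}

Let $C$ be affine and let $t:C\to\A^1_B$ be \'etale. Write $C'=C^{(p)}$, $t'=t^{(p)}$ and $F=F_C$. Since $t$ is \'etale, the map $(F,t)$ identifies $C$ with the divisor
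\[
 D=\{(y,x):x^p=t'(y)\}\subset C'\times\A^1.
\]
The collapse map onto $D$ used below is a one-twist form of the framed transfer in \cite{EK}.

\begin{lemma}\label{lem:twisted}
The map $F\otimes\id:M(C)\otimes\TT\to M(C')\otimes\TT$ is an equivalence.
\end{lemma}
\begin{proof}
The graph $\{(Fc,c)\}$ is open and closed in $\{(y,c):t'(y)=t(c)^p\}\subset C'\times C$. Remove the rest of this closed subscheme from $C'\times C$ to obtain an open subscheme $N'$. Let $N\subset C\times C$ be its inverse image under $F\times\id$. There is a commutative diagram
\[
\begin{tikzcd}
 C\times\A^1\arrow[d,"F\times\id"']&N\arrow[l]\arrow[r]\arrow[d]&\A^1\times C\arrow[d,"(x\mapsto x^p)\times\id"]\\
 C'\times\A^1&N'\arrow[l]\arrow[r]&\A^1\times C.
\end{tikzcd}
\]
The left arrows apply $t$ to the second coordinate. The right arrows are $(c_1,c)\mapsto(t(c_1)-t(c),c)$ and $(y,c)\mapsto(t'(y)-t(c)^p,c)$. All four are \'etale.

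Let $\Gamma\subset C\times\A^1$ be the graph of $t$. In the top row, the inverse images of $\Gamma$ and of $0\times C$ both equal the diagonal, which maps isomorphically onto each. In the bottom row the same holds for $D$, $0\times C$ and the graph of $F$. Excision and Lemma~\ref{lem:tate} show that $M_\Gamma(C\times\A^1)\to M_D(C'\times\A^1)$ is an equivalence.

Consequently the bottom arrow of the commutative square
\[
\begin{tikzcd}
 M(C)\otimes\TT\arrow[r,"F\otimes\id"]\arrow[d]&M(C')\otimes\TT\arrow[d]\\
 M_\Gamma(C\times\PP^1)\arrow[r]&M_D(C'\times\PP^1)
\end{tikzcd}
\]
is an equivalence. So is the left arrow, since the complement of $\Gamma$ is an affine line over $C$. Thus $F\otimes\id$ has a left inverse. By Lemma~\ref{lem:tate}, it differs from $\Phi_{M(C)\otimes\TT}$ by an automorphism. Lemma~\ref{lem:left} concludes the proof.
\end{proof}

\subsection{Removal of the twist}
\begin{proposition}\label{prop:curve}
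The map $F:M(C)\to M(C')$ is an equivalence.
\end{proposition}
\begin{proof}
Put $W_0=C'\times\A^1$, with coordinate $s$ on the second factor, and
\[
 Y_0=\{(y,s,x):x^p-s^{p-1}x=t'(y)\}\subset W_0\times\A^1.
\]
The map $(s,x):Y_0\to\A^2$ is a base change of $t'$, so $Y_0$ is smooth over $B$. The group $G=\Z/p$ acts by $x\mapsto x+s$. The projection $Y_0\to W_0$ is finite, and is a $G$-torsor where $s\ne0$. Its fibre at $s=0$ is $F:C\to C'$, and $G$ acts trivially there.

Let $W^h$ be the henselization of $W_0$ along $s=0$. The finite $W^h$-scheme $Y_0\times_{W_0}W^h$ is henselian along $C$, and the function $x$ restricts to $t$ on $C$. Since $t$ is \'etale, $x$ lifts to a retraction of this scheme onto $C$. The retraction descends to a finite stage. We obtain an affine \'etale $W\to W_0$, which is an isomorphism over $s=0$, and a $B$-morphism
\[
 r:Y=Y_0\times_{W_0}W\longrightarrow C,\qquad r\iota=\id,
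\]
where $\iota:C\to Y$ is the inclusion. Write $\pi:Y\to W$ for the projection, $\iota':C'\to W$ for the inclusion, and $Y^\circ,W^\circ$ for the loci $s\ne0$.

Consider the map of cofibre sequences
\[
\begin{tikzcd}
 M(Y^\circ)_{hG}\arrow[r]\arrow[d]&M(Y)_{hG}\arrow[r]\arrow[d]&M_C(Y)_{hG}\arrow[d]\\
 M(W^\circ)\arrow[r]&M(W)\arrow[r]&M_{C'}(W).
\end{tikzcd}
\]
The left arrow is an equivalence by \'etale descent. The smooth divisors $C$ and $C'$ are both cut out by $s$. Homotopy purity \cite[\S3, Theorem~2.23]{MV} is constructed by deformation to the normal cone, and so is natural for such a cartesian map of smooth pairs. It identifies $M_C(Y)\to M_{C'}(W)$ with the equivalence of Lemma~\ref{lem:twisted}. This map is equivariant for the trivial action on its target, and $p$ is invertible. So the right arrow is an equivalence, and hence so is the middle one.

Homotopy orbits are the image of the averaging idempotent. There is therefore a map $\sigma:M(W)\to M(Y)$ with $\sigma\pi\simeq p^{-1}\sum_{g\in G}g$. As $g\iota=\iota$, we find
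\[
 (r\sigma\iota')F\simeq r\sigma\pi\iota\simeq p^{-1}\sum_{g\in G}rg\iota\simeq\id.
\]
Apply Lemma~\ref{lem:left}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frob}]
The assertion is local on $B$ and stable under pullback, so assume $B$ affine of finite type over $\F_p$. By Mayer--Vietoris, assume that $X$ is affine and \'etale over $\A^d$. Let $X_l$ be the pullback of $X^{(p)}\to\A^d$ along the map raising the coordinates $l+1,\dots,d$ to the power $p$. Then $F_X$ is the composite $X=X_0\to\dots\to X_d=X^{(p)}$.

View $X_{l-1}$ and $X_l$ over $B'=\A^{d-1}_B$ by omitting the $l$th coordinate. Both $X_l$ and the Frobenius twist of $X_{l-1}$ over $B'$ are \'etale over $\A^1_{B'}$, and both pull back to $X_{l-1}$ along $x\mapsto x^p$. By topological invariance of the \'etale site, $X_{l-1}\to X_l$ is the relative Frobenius over $B'$. Apply Proposition~\ref{prop:curve} over $B'$, followed by $(B'\to B)_\sharp$.
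\end{proof}

\section{Effective cycles along a closed fibre}\label{sec:local}
In this section and the next, $S$ is the spectrum of a noetherian local ring with residue field $k$, and $Z=\Spec k$. Test schemes in $\Sm_S$ are affine. A \emph{chart} is an affine $S$-scheme with an \'etale map to some $\A^d_S$. For a presheaf of sets $F$, put
\[
 \hM(F)=L\bigl(\mathbf1_Z\otimes\Q[F]\bigr)\in\DAe(S,\Q).
\]
This functor preserves homotopy colimits and satisfies $\hM(F\times F')\simeq\hM(F)\otimes\hM(F')$. A stalk at a point over $Z$ is called \emph{special}. A map that is bijective on special stalks is inverted by $\hM$.

\subsection{Cycles over strictly henselian schemes}
\begin{lemma}\label{lem:hensel}
Let $U$ be a strictly henselian noetherian local $S$-scheme, let $u$ be a geometric point over its closed point, and let $X\in\Sm_S$. Cycles over $U$ have the following properties.
\begin{enumerate}
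\item The functor $\Q_{\tr}(-)(U)$ sends an open cover $X=X_1\cup X_2$ to a short exact Mayer--Vietoris sequence.
\item Let $\alpha$ be effective, and let $\alpha_u=z'+z''$ with $z',z''$ effective and disjoint. There is a unique decomposition $\alpha=\alpha'+\alpha''$ into effective cycles with $\alpha'_u=z'$ and $\alpha''_u=z''$. The cycles $\alpha'_t$ and $\alpha''_t$ are disjoint for all $t$.
\item Let $g:X\to X'$ be \'etale, and let $z\in\Q[X(u)]$ be effective, with $g$ injective on its support. Then $g_*$ is a bijection from the effective cycles $\alpha$ with $\alpha_u=z$ to the effective cycles $\alpha'$ with $\alpha'_u=g_*z$. For such $\alpha$, the map $g$ is injective on the support of every $\alpha_t$.
\item If $X$ is a chart, every cycle is a difference of effective cycles.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose splittings \eqref{eq:split} with each $T'$ integral, the $x_l$ distinct, and the $a_l$ nonzero. Each $T'$ has a point over $u$, so the degree of $\alpha$ is constant. Let $|\alpha|\subset X_U$ be the reduced union of the images of the $x_l$. It is the closure of the union of the supports of the $\alpha_t$, and so is independent of the choices. It is finite over $U$, hence a disjoint union of strictly henselian local schemes. Grouping the $x_l$ accordingly writes $\alpha$ uniquely as a sum of cycles supported on these components.

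A cycle comes from an open subscheme of $X$ exactly when $|\alpha|$ lies over it, and each component of $|\alpha|$ lies over $X_1$ or over $X_2$. This proves (i). If $\alpha$ is effective, then all $a_l$ are positive. The components of $|\alpha|$ then correspond to the points of the support of $\alpha_u$, which proves (ii).

By (ii), it suffices to prove (iii) when $z$ is supported at one point $x$. Given $\alpha'$, the \'etale map $g$ has a unique section over the strictly henselian scheme $|\alpha'|$ that passes through $x$. Composing a splitting of $\alpha'$ with this section defines a cycle lifting $\alpha'$. If $\alpha$ is any effective lift with $\alpha_u=z$, the composite $|\alpha|\to|\alpha'|\to X_U$ and the inclusion are maps over $X'$ which agree at the closed point. They are therefore equal. This gives uniqueness and the injectivity statement.

For (iv), let $t_1,\dots,t_d$ be the coordinates of the chart. Choose monic polynomials $P_e$ over $U$ with $P_e(t_e)=0$ on $|\alpha|$. These equations define a subscheme of $X_U$ that is flat, separated and quasi-finite over $U$. Its finite part $W$ is open and closed, and contains $|\alpha|$. Since the multiplicities of $\alpha$ are bounded, $\alpha+N[W]$ is effective for large $N$. Compare \cite[Lemma~3.8]{VoevEM} and \cite[\S4.2]{Zhang}.
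\end{proof}

\subsection{Reduction to perfected symmetric powers}
For a $k$-scheme $V$, let $V^{\pf}$ be its perfection if $\operatorname{char}k=p>0$, and $V$ itself if $\operatorname{char}k=0$. By a \emph{variety} we mean a scheme $V^{\pf}$ with $V$ separated of finite type over $k$. Products of varieties are taken over $k^{\pf}$. Write $\mathbf A=(\A^1_k)^{\pf}$. A variety $V$ defines a presheaf on $\Sm_S$ by
\[
 V^\flat(U)=\Hom_k(U_k^{\pf},V).
\]
Its special stalks are given by the same formula, with $U$ a strict henselization. In that case $U_k^{\pf}$ is again strictly henselian. For a map of presheaves $F\to\Pi^\flat$ and a morphism of varieties $V\to\Pi$, put
\[
 F|_V=F\times_{\Pi^\flat}V^\flat.
\]

Let $X$ be a chart. Define $\cC_n(X)(U)$ to be the set of effective cycles over $U$, of constant degree $n$, whose multiplicities at the geometric points of $U_k$ are integers. Away from $U_k$ the multiplicities may be fractions. These conditions are constructible, so by Lemma~\ref{lem:finitary} they also describe the stalks. Put
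\[
 \cP_n(X)=\cC_1(X)^n/\Sigma_n,\qquad \Pi_n(X)=(\Sym^n_kX_k)^{\pf},
\]
where the first quotient is the presheaf of orbit sets. Addition of cycles defines $\cP_n(X)\to\cC_n(X)$.

\begin{lemma}\label{lem:reduction}
There is a unique map $\cC_n(X)\to\Pi_n(X)^\flat$, $\alpha\mapsto\bar\alpha$, such that $\bar\alpha(t)=\alpha_t$ at every geometric point $t$ of $U_k$.
\end{lemma}
\begin{proof}
Uniqueness and naturality hold because $U_k^{\pf}$ is reduced. For existence, work on a connected component $T$ of $U_k$, which is normal. Split $\alpha$ over an integral finite cover $T'\to T$. By the condition at the generic point, the splitting has the form $[x_1]+\dots+[x_n]$. It defines a morphism from $T'$ to the affine scheme $\Sym^n_kX_k$, whose value at a geometric point depends only on the image of that point in $T$.

The pullback of a function on $\Sym^n_kX_k$ therefore has the same image under all $k(T)$-embeddings of $k(T')$ into an algebraic closure. It is thus purely inseparable over $k(T)$. It is also integral over $\mathcal O(T)$, so it lies in $\mathcal O(T^{\pf})$.
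\end{proof}

Let $D_{a,b}\subset\Pi_a(X)\times\Pi_b(X)$ be the open set of disjoint pairs. Let $I_n\subset\Pi_n(X)$ be the open set of zero-cycles on whose support $X\to\A^d$ is injective. The maps
\[
 D_{a,b}\longrightarrow\Pi_{a+b}(X),\qquad I_n\longrightarrow\Pi_n(\A^d)
\]
are \'etale. This can be checked before perfection and over $\bar k$. There the completed local ring of a symmetric power at $\sum m_x[x]$ is the completed tensor product of the rings $(\widehat{\mathcal O}_x^{\,\widehat\otimes m_x})^{\Sigma_{m_x}}$.

\begin{lemma}\label{lem:etale-change}
For $\mathcal A=\cC$ and for $\mathcal A=\cP$, addition and pushforward induce maps
\[
 \bigl(\mathcal A_a(X)\times\mathcal A_b(X)\bigr)|_{D_{a,b}}\longrightarrow\mathcal A_{a+b}(X)|_{D_{a,b}},
 \qquad
 \mathcal A_n(X)|_{I_n}\longrightarrow\mathcal A_n(\A^d)|_{I_n}
\]
that are bijective on special stalks.
\end{lemma}
\begin{proof}
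Let $V\to\Pi$ be \'etale. By Hensel's lemma, an element of a special stalk of $F|_V$ is an element of the stalk of $F$, together with a lift to $V$ of the value of its reduction at the closed point $u$. For $\cC$, the assertions are thus parts (ii) and (iii) of Lemma~\ref{lem:hensel}. The last sentence of each part shows that the condition on multiplicities is preserved. For $\cP$, note that each member of $\cC_1$ has a single point as its value at $u$. An unordered tuple is therefore sorted, or lifted, one member at a time.
\end{proof}

\subsection{Cycles of degree one}
Let $\mu:\A^d\times\A^1\times\A^d\to\A^d$ be the map $\mu(x,\lambda,c)=(1-\lambda)x+\lambda c$. For $\alpha\in\cC_n(\A^d)$, $\Lambda\in\cC_1(\A^1)$ and $\rho\in\cC_1(\A^d)$, put
\[
 \mu(\alpha,\Lambda,\rho)=\mu_*(\alpha\times\Lambda\times\rho)\in\cC_n(\A^d).
\]
This operation is additive in $\alpha$ and satisfies
\begin{equation}\label{eq:ends}
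 \mu(\alpha,[0],\rho)=\alpha,\qquad\mu(\alpha,[1],\rho)=n\rho.
\end{equation}

\begin{proposition}\label{prop:degree-one}
Let $X$ be a chart.
\begin{enumerate}
\item The functor $\hM$ inverts every base change of $\cC_1(X)\to\Pi_1(X)^\flat$.
\item The functor $\hM$ inverts the graph map $h_X\to\cC_1(X)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Since $I_1=\Pi_1(X)$, Lemma~\ref{lem:etale-change} reduces us to $X=\A^d$. Let $U$ be affine and let $c\in\mathcal O(U_k^{\pf})^d$. Choose a power $q$ of the characteristic exponent of $k$ with $c_e^q\in\mathcal O(U_k)$ for all $e$, and lift $c_e^q$ to $a_e\in\mathcal O(U)$. The cycle
\[
 \rho=q^{-d}\bigl[\,t_1^q=a_1,\ \dots,\ t_d^q=a_d\,\bigr]
\]
lies in $\cC_1(\A^d)(U)$ and has reduction $c$. If $\alpha$ has reduction $c$, then so does $\mu(\alpha,[\lambda],\rho)$ for every $\lambda$. By \eqref{eq:ends}, this contracts the presheaf of lifts of $c$ onto the section $\rho$. Apply Lemma~\ref{lem:fibres}.

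(ii) By (i), it suffices to treat the composite $h_X\to i_*h_{X_k}\to\Pi_1(X)^\flat$. The first map is inverted by Lemma~\ref{lem:closed}(ii). The second is the identity in characteristic zero. In characteristic $p$,
\[
 \Pi_1(X)^\flat=\colim_e i_*h_{X_k^{(p^e)}},
\]
with relative Frobenius morphisms as transition maps. These are inverted by Theorem~\ref{thm:frob} over $k$ and Lemma~\ref{lem:closed}(i).
\end{proof}

\section{Splitting errors and contraction onto diagonals}\label{sec:error}
We now compare $\cP_n(X)$ with $\cC_n(X)$. For a tuple $\bn=(n_1,\dots,n_m)$ of positive integers, let $\cP_\bn(X)$, $\cC_\bn(X)$ and $\Pi_\bn(X)$ be the products of the corresponding objects for $n_1,\dots,n_m$. For a morphism of varieties $V\to\Pi_\bn(X)$, define
\[
 \cE_{\bn,X}(V)=\cofib\Bigl(\hM\bigl(\cP_\bn(X)|_V\bigr)\longrightarrow\hM\bigl(\cC_\bn(X)|_V\bigr)\Bigr).
\]
We omit the subscripts when they are clear.

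\begin{lemma}\label{lem:excision}
The functor $\cE$ on varieties over $\Pi_\bn(X)$ has the following properties.
\begin{enumerate}
\item Let $\{V_l\to V\}$ be a finite \'etale covering family, by which we mean finitely many jointly surjective \'etale morphisms. If $\cE$ vanishes on every variety \'etale over some $V_l$, then $\cE(V)=0$.
\item Let $V'\to V$ be \'etale and an isomorphism over a closed subvariety $Y\subset V$. If $\cE$ vanishes on $V\setminus Y$ and on its inverse image, then $\cE(V')\simeq\cE(V)$.
\item The projection induces $\cE(V\times\mathbf A)\simeq\cE(V)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Special stalks of $V^\flat$ are sets of points with values in strictly henselian schemes. In (i), the map $\coprod V_l^\flat\to V^\flat$ is therefore surjective on special stalks. This remains true after base change to $\cP_\bn$ or $\cC_\bn$, so $\cE(V)$ is the colimit of $\cE$ over the \v Cech nerve. In (ii), the square formed by $V'$, $V$ and the two open complements gives a pushout of sets along injections on special stalks. This too survives base change. For (iii), we have $F|_{V\times\mathbf A}=F|_V\times\mathbf A^\flat$, and scalar multiplication contracts $\mathbf A^\flat$.
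\end{proof}

\begin{proposition}[Splitting of cycles]\label{prop:splitting}
Let $X$ be a chart, $\bn$ a tuple, and $j\ge0$. If $V$ is a variety \'etale over $\Pi_\bn(X)\times\mathbf A^j$, then $\cE_{\bn,X}(V)=0$. In particular, $\hM$ inverts $\cP_n(X)\to\cC_n(X)$ for every $n$.
\end{proposition}
\begin{proof}
We induct on $\sum(n_i-1)$, for all $X$ and $j$ at once. If every $n_i$ is $1$, then $\cP_\bn=\cC_\bn$. For the induction step, write $\Pi=\Pi_\bn(X)$, and let $\Delta\subset\Pi$ be the closed set of points of the form $(n_1[x_1],\dots,n_m[x_m])$.

\emph{Step 1: away from the diagonal.} The complement of $\Delta$ is covered by the \'etale maps obtained by replacing one factor $\Pi_{n_i}(X)$ by $D_{a,b}$, where $a+b=n_i$ and $a,b\ge1$. For a variety over the source of such a map, Lemma~\ref{lem:etale-change} identifies $\cE_{\bn,X}$ with $\cE_{\bn',X}$, where $\bn'$ has $a,b$ in place of $n_i$. By induction and Lemma~\ref{lem:excision}(i),
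\begin{equation}\label{eq:off}
 \cE(V)=0\quad\text{if $V$ is \'etale over $(\Pi\setminus\Delta)\times\mathbf A^j$, for any $j$.}
\end{equation}

\emph{Step 2: passage to affine space.} The open sets $\Pi\setminus\Delta$ and $\prod I_{n_i}$ cover $\Pi$. The second is \'etale over $\Pi_\bn(\A^d)$, and over it Lemma~\ref{lem:etale-change} identifies $\cE_{\bn,X}$ with $\cE_{\bn,\A^d}$. By Lemma~\ref{lem:excision}(i), we may assume from now on that $X=\A^d$.

\emph{Step 3: a homotopy over the residue field.} There are morphisms $r_i:\Pi\to\mathbf A^d$ with
\[
 r_i(n_1[x_1],\dots,n_m[x_m])=x_i.
\]
In characteristic zero, take the mean of the $i$th zero-cycle. In characteristic $p$, write $n_i=qb$ with $q$ a power of $p$ and $p\nmid b$. In each coordinate take $(e_q/b)^{1/q}$, where $e_q$ is the $q$th elementary symmetric function of the $n_i$ points. This works because $\binom{qb}{q}\equiv b\pmod p$.

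Define $H:\Pi\times\mathbf A\to\Pi$ by moving each point $x$ of the $i$th zero-cycle of $z$ to $(1-\lambda)x+\lambda r_i(z)$. Then $H(z,0)=z$ for all $z$, and $H(z,\lambda)=z$ for $z\in\Delta$.

\emph{Step 4: lifting the homotopy to $V$.} Let $(f,w):V\to\Pi\times\mathbf A^j$ be the given \'etale map, and let $Y=f^{-1}(\Delta)$ with its reduced structure. The variety
\[
 \{(v,\lambda,v')\in V\times\mathbf A\times V:\ f(v')=H(f(v),\lambda),\ w(v')=w(v)\}
\]
is \'etale over $V\times\mathbf A$ through $(v,\lambda)$. Over $Y\times\mathbf A$ it has the section $v'=v$, which is open and closed in the inverse image of $Y\times\mathbf A$. Delete the rest of that inverse image and call the result $N$. Thus $N\to V\times\mathbf A$ is \'etale and is an isomorphism over $Y\times\mathbf A$. Put
\[
 N_0=\{(v,0,v):v\in V\}\subset N,\qquad N_1=N\cap\{\lambda=1\}.
\]
Regard all three as varieties over $\Pi$ through $f(v)$. By \eqref{eq:off} and Lemma~\ref{lem:excision}(ii) and (iii), the projection $v$ induces equivalences $\cE(N)\simeq\cE(V\times\mathbf A)\simeq\cE(V)$ and $\cE(N_1)\simeq\cE(V)$. Hence
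\begin{equation}\label{eq:N1}
 \cE(N_1)\xrightarrow{\ \simeq\ }\cE(N).
\end{equation}

\emph{Step 5: lifting the homotopy to cycles.} Let $\cC^+$ be the presheaf of tuples $(\alpha,\nu,\Lambda,\rho)$ in which
\begin{itemize}
\item $(\alpha,\nu)$ is a section of $\cC_\bn|_N$, with $\nu=(v,\lambda,v')$;
\item $\Lambda\in\cC_1(\A^1)$ has reduction $\lambda$;
\item $\rho=(\rho_i)$, where $\rho_i\in\cC_1(\A^d)$ has reduction $r_i(f(v))$.
\end{itemize}
For $\epsilon=0,1$, let $\cC^\epsilon\subset\cC^+$ be defined by $\nu\in N_\epsilon^\flat$ and $\Lambda=[\epsilon]$. Define $\cP^+$ and $\cP^\epsilon$ in the same way from $\cP_\bn$. Let $\cE^+$ and $\cE^\epsilon$ be the cofibres of the addition maps after applying $\hM$. By Proposition~\ref{prop:degree-one}(i), forgetting $\Lambda$ and $\rho$ gives equivalences
\[
 \cE^+\simeq\cE(N),\qquad\cE^\epsilon\simeq\cE(N_\epsilon).
\]
In view of \eqref{eq:N1}, the map $\cE^1\to\cE^+$ is an equivalence.

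The tuple of cycles $\mu(\alpha_i,\Lambda,\rho_i)$ has reduction $H(f(v),\lambda)=f(v')$. We therefore have a map
\[
 \cC^+\longrightarrow\cC_\bn|_V,\qquad
 (\alpha,\nu,\Lambda,\rho)\longmapsto\bigl((\mu(\alpha_i,\Lambda,\rho_i))_i,\ v'\bigr).
\]
Applying $\mu(-,\Lambda,\rho_i)$ to each member of the $i$th unordered tuple likewise defines $\cP^+\to\cP_\bn|_V$. Since $\mu$ is additive in its first variable, these two maps commute strictly with addition. They induce
\[
 \Theta:\cE^+\longrightarrow\cE(V).
\]

Consider the map $\cC^1\to\cP_\bn|_V$ whose value consists of $v'$ and, for each $i$, of $n_i$ copies of $\rho_i$. By \eqref{eq:ends}, it makes both triangles commute in
\[
\begin{tikzcd}
 \cP^1\arrow[r]\arrow[d]&\cP_\bn|_V\arrow[d]\\
 \cC^1\arrow[r]\arrow[ur]&\cC_\bn|_V.
\end{tikzcd}
\]
So $\Theta$ is zero on $\cE^1$, and hence $\Theta=0$. On the other hand, \eqref{eq:ends} shows that the restriction of $\Theta$ to $\cE^0$ is the forgetful equivalence $\cE^0\simeq\cE(N_0)=\cE(V)$. It follows that $\cE(V)=0$.
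\end{proof}

\section{Rational cycles and proof of the main theorem}\label{sec:conclusion}

\subsection{Group completion}
\begin{proposition}\label{prop:closed-fibre}
Let $S$ be noetherian and local, with closed point $Z$. For every $X\in\Sm_S$, the complex $\mathbf1_Z\otimes K_S(X)\otimes\Q$ is motivically trivial.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:hensel}(i) we may assume that $X$ is a chart. Consider the map of presheaves of cancellative commutative monoids
\[
 A=\coprod_{n\ge0}h_X^n/\Sigma_n\longrightarrow A'=\coprod_{n\ge0}\cC_n(X).
\]
Rational coinvariants of a finite group are exact, so $\hM(F^n/\Sigma_n)\simeq(\hM(F)^{\otimes n})_{h\Sigma_n}$ for $n\ge1$. By Proposition~\ref{prop:degree-one}(ii), $\hM$ therefore inverts $h_X^n/\Sigma_n\to\cP_n(X)$. By Proposition~\ref{prop:splitting} it inverts $A\to A'$, and hence all finite powers of this map.

For a cancellative commutative monoid $A$ and $r\ge1$, the iterated bar construction $B^rA$ is an Eilenberg--MacLane space $K(A^{\mathrm{gp}},r)$. Consequently there is a natural equivalence
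\[
 A^{\mathrm{gp}}\otimes\Q\simeq\colim_r\widetilde\Q[B^rA][-r],
\]
where $\widetilde\Q[-]$ denotes reduced chains. In each simplicial degree, $B^rA$ is a finite power of $A$. Applying the formula sectionwise, we see that $L(\mathbf1_Z\otimes-)$ inverts $A^{\mathrm{gp}}\otimes\Q\to A'^{\mathrm{gp}}\otimes\Q$.

The source of this map is $\Q[X]$. On a special stalk, $A'$ is a submonoid of $\Q_{\tr}(X)$ containing a positive multiple of every effective cycle. By Lemma~\ref{lem:hensel}(iv), the map $A'^{\mathrm{gp}}\otimes\Q\to\Q_{\tr}(X)$ is bijective on special stalks. The composite is the graph map.
\end{proof}

\subsection{Induction on the dimension}
\begin{lemma}\label{lem:local-rings}
Let $S$ be noetherian of finite dimension. An object of $P(S,\Q)$ is motivically trivial if its pullbacks to the local rings of $S$ are.
\end{lemma}
\begin{proof}
Let $F$ be the object and let $f:\Spec\mathcal O_{S,s}\to S$. By Lemma~\ref{lem:continuity}, the presheaf $f^*LF$ is local. It is motivically equivalent to $f^*F$, so it is zero. Every stalk of $LF$ at a point over $s$ is a stalk of $f^*LF$. Thus all stalks of $LF$ vanish.
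\end{proof}

\begin{theorem}[Rational comparison]\label{thm:rational}
Let $S$ be noetherian of finite dimension. Then $K_S(X)\otimes\Q$ is motivically trivial for every $X\in\Sm_S$.
\end{theorem}
\begin{proof}
Induct on $\dim S$, starting with the empty scheme. Formation of $K_S(X)$ commutes with restriction to open subschemes. On affine test schemes it also commutes with pullback to local rings, by Lemmas~\ref{lem:continuity} and~\ref{lem:finitary}. By Lemma~\ref{lem:local-rings} we may thus assume that $S$ is local. The complement of the closed point has smaller dimension, so the theorem holds over it. Conclude by Lemma~\ref{lem:closed}(iii) and Proposition~\ref{prop:closed-fibre}.
\end{proof}

\subsection{Arbitrary bases and coefficients}
\begin{proof}[Proof of Theorems~\ref{thm:graph} and~\ref{thm:main}]
Theorem~\ref{thm:rational} and Proposition~\ref{prop:reduction} give Theorem~\ref{thm:graph}. By Proposition~\ref{prop:criterion}, $F^{\eff}_{S,R}$ is an equivalence. It is symmetric monoidal and natural by construction. The two stable categories are obtained by inverting $\TT$ and its image, so the stable comparison follows.
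\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:loc}]
The equivalences of Theorem~\ref{thm:main} commute with pullbacks, and hence with their adjoints. It therefore suffices to work in $\DAe$, where the statement is the gluing theorem of Morel and Voevodsky. We recall why it holds in our generality. On local objects $i_*$ agrees with $\mathbf1_Z\otimes i_*$, so it preserves colimits by Lemma~\ref{lem:closed}(i). Lemma~\ref{lem:closed}(ii) gives the cofibre sequence on the generators $M(X)$, and thus everywhere. Applied to $i_*E$, the sequence shows that $i_*$ inverts the counit $i^*i_*E\to E$. Finally, $i_*$ is conservative, because smooth $Z$-schemes lift Zariski locally to $S$.

With rational coefficients, Nisnevich and \'etale motives with transfers coincide \cite[Proposition~2.2.10]{CDEt}. This gives the last assertion.
\end{proof}

\begin{remark}[The role of \'etale descent]
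Theorems~\ref{thm:main} and~\ref{thm:frob} fail for the Nisnevich topology, even over $\F_p$ with rational coefficients. Let $E$ be an elliptic curve. The rule $U\mapsto\Q[E(U)]$ on connected smooth schemes is birational and $\A^1$-invariant. It therefore satisfies Nisnevich excision and is the effective Nisnevich motive of $E$ without transfers. Its section $[\id_E]$ is not in the image of Frobenius. By contrast, Frobenius is invertible among rational finite correspondences.
\end{remark}

\section{Framed transfers and spherical coefficients}\label{sec:framed}
Here $\gamma^*\dashv\gamma_*$ denotes the adjunction between presheaves of spectra on $\Sm_S$ and product-preserving presheaves of spectra on the category of framed correspondences \cite{EHKSY}. The category $\SH^{S^1,\fr}_{\et}(S)$ consists of those $F$ for which $\gamma_*F$ is an $\A^1$-invariant \'etale hypersheaf. Categories without the subscript use the Nisnevich topology. We use the following results.
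\begin{enumerate}[label=\textup{(\alph*)}]
\item The functor $\gamma_*$ commutes with Nisnevich motivic localization \cite[\S3.2]{EHKSY}, and $\gamma_*:\SH^{S^1,\fr}\to\SH^{S^1}$ commutes with arbitrary base change \cite[Lemma~16]{Hoyois}.
\item After inverting $\TT$, the functor $\gamma^*:\SH(S)\to\SH^{\fr}(S)$ is an equivalence \cite[Theorem~18]{Hoyois}.
\item For a perfect field $k$, the functors $\SH^{S^1,\fr}(k)\to\SH^{\fr}(k)$ and $\DM^{\eff}(k,\Q)\to\DM(k,\Q)$ are fully faithful; see \cite[\S3.5]{EHKSY} and \cite{VoevCancel}.
\item If $\ell$ is invertible on $S$, then $\TT$ is invertible in the $\ell$-completion of $\SH^{S^1}_{\et}(S)$. If $\ell=0$ on $S$, this completion vanishes \cite[Theorems~3.1 and~A.1]{Bachmann}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:framed}]
Let $K\in\SH^{S^1}_{\et}(S)$ be the localized cofibre of $\Sigma^\infty_+X\to\gamma_*\gamma^*\Sigma^\infty_+X$. By the proof of Proposition~\ref{prop:criterion}, it suffices to show that $K=0$ for every $X\in\Sm_S$. By (a), formation of $K$ commutes with base change. So we may assume that $S$ is of finite type over $\Z$. We show that $K/\ell=0$ for all primes $\ell$ and that $K\otimes\Q=0$.

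Lemma~\ref{lem:closed} holds for spectra with the same proof. Together with the second part of (d), it reduces the vanishing of $K/\ell$ to the case in which $\ell$ is invertible. Then $\TT$ is invertible in the $\ell$-completions of both categories of the theorem. Their comparison is thus obtained from (b) by \'etale localization and $\ell$-completion, and is an equivalence.

To deduce that $K/\ell=0$, we need $\gamma_*$ to commute with \'etale motivic localization. Given (a), it suffices that $\gamma_*\gamma^*$ send each \'etale hypercover $Y_\bullet\to Y$ to a stalkwise equivalence. A framed correspondence from $U$ to $Y$ consists of a framed finite syntomic $U$-scheme $W$ and a point of $Y(W)$. If $U$ is strictly henselian, then $W$ is a finite sum of strictly henselian schemes, so $|Y_\bullet(W)|\simeq Y(W)$. The claim follows on taking the colimit over the space of framed $W$ and group completing.

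We turn to $K\otimes\Q\in\DAe(S,\Q)$. By Lemma~\ref{lem:local-rings}, localization, and induction on the dimension, its vanishing can be checked over the residue fields of $S$. By Theorem~\ref{thm:frob}, pullback along the Frobenius of a field is an equivalence. By Lemma~\ref{lem:continuity}, pullback to the perfect closure is then conservative. So assume $S=\Spec k$ with $k$ perfect.

Let $\sigma:\SH^{S^1}(k)\rightleftarrows\SH(k):\omega$ be the stabilization adjunction, and put $E=\Sigma^\infty_+X\otimes\Q$. The functor $\omega$ preserves colimits. By (a), (b) and (c), the object $K\otimes\Q$ is the \'etale motivic localization of the cofibre of
\[
 E\longrightarrow\omega\sigma E=\omega\bigl((\sigma E)_+\bigr)\oplus\omega\bigl((\sigma E)_-\bigr),
\]
where we use Morel's splitting of $\SH(k)_\Q$. The minus part vanishes over $k(\sqrt{-1})$, so the second summand has zero \'etale stalks. The plus part is $\DA_{\et}(k,\Q)$ by \cite[Theorems~16.2.13 and~16.2.18]{CD}. The localized map is therefore the unit of the adjunction $\DAe(k,\Q)\rightleftarrows\DA_{\et}(k,\Q)$ at $M(X)$. By Theorem~\ref{thm:main} and the second part of (c), this unit is an equivalence. Hence $K\otimes\Q=0$.
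\end{proof}

\end{document}
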